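\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}

\title{Optimality of even unimodular lattices among\\
sphere packings with forbidden distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture of Gon\c{c}alves and Vedana is proved: every even unimodular
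lattice is a densest sphere packing, once finitely many intervals of
distances are forbidden.  It is shown that a subset of $\R^d$ whose squared
distances up to $12d$ are even integers has at most one point per unit
volume, and that a periodic set attaining this bound is a translate of an
even unimodular lattice.  The cutoff is optimal up to a constant factor.
The proof rests on a volume estimate for truncated Voronoi cells of integral
lattices, obtained from a valence argument for theta constants.  More
generally, in every dimension the even lattices of least determinant are
optimal.  As byproducts, the square and cubic lattices are shown to be
optimal for suitable finite sets of allowed distances, and a periodicity
conjecture for packings of the line is disproved.
\end{abstract}

\section{General introduction}
\label{sec:genintro}

In this article we solve a constrained sphere packing problem in every
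dimension.  The constraint is that two centers which are close together must
lie at one of finitely many prescribed distances.  Distant centers are
unrestricted, and no periodicity is assumed.  Problems of this kind were
introduced by Gon\c{c}alves and Vedana~\cite{GV}, who conjectured that each
even unimodular lattice solves one of them.

Exact solutions of packing problems have come mainly from two methods.
\begin{enumerate}
\item One may assign a region of space to each sphere, such as a truncated
  Voronoi cell, and bound its volume from below.  This is the classical
  method in the plane~\cite{FejesToth}, and a much elaborated version
  underlies Hales's solution in dimension~$3$~\cite{Hales}.
\item One may construct an auxiliary function for the linear programming
  bound of Cohn and Elkies~\cite{CohnElkies}.  This was done with
  quasi-modular forms by Viazovska~\cite{Viazovska} in dimension~$8$, and by
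  Cohn, Kumar, Miller, Radchenko and Viazovska~\cite{CKMRV} in
  dimension~$24$.  Related Fourier eigenfunctions in higher dimensions were
  constructed in~\cite{FGH}.
\end{enumerate}
Gon\c{c}alves and Vedana use the second method.  With computer assistance
they solve a constrained problem in dimension~$48$.  In further dimensions up
to~$1200$ their auxiliary functions give results for periodic packings that
satisfy a spectral hypothesis.

Our approach is of the first kind, though modular forms play a role in it.
The constraint forces the neighbors of each center to generate an even
lattice.  That lattice may have low rank, and it may change from one center
to the next.  What is needed is therefore a lower bound, uniform over all
such lattices, for the volume of the part of the Voronoi cell near the
origin.  Lower bounds for the Gaussian measure of Voronoi cells are central
to the reverse Minkowski theorem of Regev and Stephens-Davidowitz~\cite{RSD},
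which applies to a larger class of lattices.  For integral lattices we obtain
a bound with explicit constants, by combining the modularity of theta
constants with Zarhin's trick and Kneser's sumset inequality.
(See Cor.~\ref{cor:volume}.)  No machine computation is involved.

\section{Motivation and the first theorem}
\label{sec:intro}

A \emph{lattice} will mean a discrete subgroup $\Lambda\subset\R^d$, of any
rank, and the \emph{norm} of a vector will mean its squared length.  A
lattice is integral if its inner products are integers, and even if its norms
are even integers.  Its Gram determinant is written $\det\Lambda$.  Its
covolume $\covol\Lambda$ is $\sqrt{\det\Lambda}$ if the rank is~$d$, and
$\infty$ otherwise.  A \emph{unimodular} lattice is an integral one of
covolume~$1$.  Even unimodular lattices exist exactly when $8\mid d$.  (For
these and other standard facts, see~\cite{SPLAG}.)  The density of a discrete
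set $X\subset\R^d$ is
\[
  \rho(X)=\limsup_{t\to\infty}\,(2t)^{-d}\,\#\bigl(X\cap[-t,t]^d\bigr),
\]
and $X$ is \emph{periodic} if it is a nonempty finite union of cosets of a
lattice of rank~$d$.

If \emph{all} squared distances in $X$ are even integers, then $X$ lies in a
translate of an even lattice, so $\rho(X)\le1$.  One may ask whether finitely
many of these conditions already suffice.

\begin{definition}
\label{def:even}
Let $l\ge2$.  A set $X\subset\R^d$ is \emph{$l$-even} if $|x-x'|^2$ is an
even integer whenever $x,x'\in X$ and $|x-x'|^2\le l$.

If $a$ is the minimal norm of some even unimodular lattice in $\R^d$, then
$L(a,d)$ is the least even $l\ge a$ such that $\rho(X)\le1$ for every
$X\subset\R^d$ whose nonzero squared distances lie in
\begin{equation}
\label{eq:allowed}
  \{a,a+2,\dots,l\}\cup(l,\infty).
\end{equation}
If there is no such $l$, then $L(a,d)=\infty$.
\end{definition}

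The sets satisfying~(\ref{eq:allowed}) are the sets of centers of packings by
spheres of diameter $\sqrt a$ in which finitely many intervals of distances
are forbidden.  They are $l$-even, and every even unimodular lattice of
minimal norm~$a$ is among them.  So $L(a,d)<\infty$ says that such a lattice
solves a finitely constrained packing problem.  Gon\c{c}alves and Vedana
\cite[Conj.~3]{GV} conjectured that $L(a,d)$ is always finite.

Three cases are recorded in~\cite{GV} as known.  The theorems
of~\cite{Viazovska,CKMRV} say that $L(2,8)=2$ and $L(4,24)=4$, and
\cite[Thm.~1]{GV} implies $L(6,48)\le10$.  The result
\cite[Thm.~2]{GV} covers extremal lattices with $d\le1200$ and
$d\not\equiv16\pmod{24}$.  Outside the three dimensions just named, it
compares them only with periodic packings for which the dual of the period
lattice has no short vectors.  The conjecture is proved in full by the
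following theorem, which also determines the order of growth of~$L(a,d)$.

\begin{theorem}
\label{thm:main}
In each dimension $d$ divisible by $8$, the following hold.
\begin{enumerate}
\item If $l\ge32d/3$, every $l$-even set $X\subset\R^d$ has $\rho(X)\le1$.
\item If $l\ge12d$, a periodic $l$-even set has density $1$ if and only if it
  is a translate of an even unimodular lattice.
\item If $a$ is the minimal norm of an even unimodular lattice in $\R^d$,
  then
  \[
    \frac{d}{2\pi e}<L(a,d)\le 11\,d .
  \]
  Moreover, $L(2,d)>\frac12\lfloor d/3\rfloor$.
\end{enumerate}
\end{theorem}

\begin{remark}
Extremality is not required.  The theorem applies, for instance, to
$E_8\oplus E_8$, to $D_{16}^+$, and to all the Niemeier lattices, which are
singled out in~\cite{GV} as open cases.
\end{remark}

The remainder of the article is organized as follows.
In~\S\,\ref{sec:theta} the volume estimate for integral lattices is derived.
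Theorem~\ref{thm:main}(1) is deduced from it in~\S\,\ref{sec:part1}, and the
other two parts are proved in~\S\,\ref{sec:part23}.  In~\S\,\ref{sec:final}
the theorem is extended to dimensions not divisible by~$8$, and a question
of~\cite{GV} on the square lattice is answered.  The Appendix, which is
independent of the rest, disproves the periodicity conjecture of~\cite{GV}
for packings of the line.

\section{Theta constants and Voronoi cell inequalities}
\label{sec:theta}

The closed ball of radius $r$ about $x$ is denoted $B(x,r)$, and
$B(r)=B(0,r)$.  The Voronoi cell of a lattice $\Lambda\subset\R^d$ is
\[
  V(\Lambda)=\{y\in\R^d:\ |y|\le|y-v|\text{ for all }v\in\Lambda\}.
\]
It is a closed convex set of volume $\covol\Lambda$ with $0$ in its interior,
and it shrinks when $\Lambda$ is enlarged.  If $\Lambda$ has rank~$d$, then
$V(\Lambda)$ is a polytope, and the largest length of a point in it is the
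covering radius $\mu(\Lambda)$.

We begin with the second moment of $V(\Gamma)$ for unimodular~$\Gamma$.  The
following bound is of a type familiar from the theory of heights of theta
divisors (cf.~\cite{Autissier,deJongShokrieh}), and no novelty is claimed
for it.  A direct proof is included.  It amounts to the valence formula for a
product of theta constants.

\begin{proposition}
\label{prop:moment}
If\/ $\Gamma\subset\R^n$ is unimodular, even or odd, then
\begin{equation}
\label{eq:moment}
  \int_{V(\Gamma)}|y|^2\,dy\le\frac n{12}.
\end{equation}
\end{proposition}

\begin{proof}
For $p,q\in\R^n$ and $\tau$ in the upper half plane $\mathfrak H$, let
\[
  \Theta(p,q;\tau)=\sum_{v\in\Gamma}
  \exp\bigl(\pi\ii\tau|v+p|^2+2\pi\ii\langle v+p,q\rangle\bigr).
\]
This is holomorphic in $\tau$, and its absolute value depends only on the
classes of $p,q$ modulo~$\Gamma$.  The map $v\mapsto|v|^2\bmod2$ is additive
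and $\Gamma$ is self-dual.  Hence there is a $w\in\Gamma$ with
$|v|^2\equiv\langle v,w\rangle\pmod2$ for all $v\in\Gamma$.  By expanding
$|v+p|^2$, and by Poisson summation, one has respectively
\begin{subequations}
\label{eq:laws}
\begin{align}
  |\Theta(p,q;\tau+1)|&=|\Theta(p,\,p+q+w/2;\tau)|,\\
  |\Theta(p,q;-1/\tau)|&=|\tau|^{n/2}\,|\Theta(-q,p;\tau)|.
\end{align}
\end{subequations}

Let $N$ be a positive even integer, and $A=N^{-1}\Gamma/\Gamma$.  Let
$S\subset A\times A$ consist of the pairs $(p,q)$ for which
$\Theta(p,q;\cdot)$ is not identically zero.  The two substitutions on
$(p,q)$ in~(\ref{eq:laws}) are permutations of $A\times A$, and they
preserve~$S$.  Choose representatives of the classes, and define
\[
  F(\tau)=\prod_{(p,q)\in S}\frac{\Theta(p,q;\tau)}{\eta(\tau)^n},
\]
where $\eta$ is the Dedekind eta function.  Then $F$ is holomorphic on
$\mathfrak H$ and not identically zero.  Since $|\eta(\tau+1)|=|\eta(\tau)|$
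and $|\eta(-1/\tau)|=|\tau|^{1/2}|\eta(\tau)|$, the function $|F|$ is
invariant under $\mathit{PSL}(2,\Z)$.

Write $D(p)=\dist(p,\Gamma)^2$.  As $t=\Im\tau\to\infty$, one has
\[
  |\Theta(p,q;\tau)|\le\Theta(p,0;\ii t)=O\bigl(e^{-\pi tD(p)}\bigr),
  \qquad |\eta(\tau)|\sim e^{-\pi t/12},
\]
uniformly in $\Re\tau$.  Suppose that $\sum_{(p,q)\in S}(D(p)-n/12)$ were
positive.  Then $|F|$ would tend to zero at the cusp of the standard
fundamental domain, and would attain its maximum in~$\mathfrak H$.  By the
maximum principle $F$ would be constant, hence zero, which it is not.
Therefore
\begin{equation}
\label{eq:valence}
  \sum_{(p,q)\in S}D(p)\le\frac n{12}\,\#S\le\frac n{12}\,N^{2n}.
\end{equation}

If $p\in N^{-1}\Gamma$ is interior to $V(\Gamma)$, the term $v=0$ dominates
the theta series as $t\to\infty$.  So $(p,q)\in S$ for each of the $N^n$
classes~$q$.  Such points $p$ are distinct modulo~$\Gamma$ and have
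$D(p)=|p|^2$.  Hence~(\ref{eq:valence}) implies
\[
  N^{-n}\sum_{p\in N^{-1}\Gamma\,\cap\,\operatorname{int}V(\Gamma)}|p|^2
  \le\frac n{12}.
\]
The left side is a Riemann sum for the integral in~(\ref{eq:moment}).  Let
$N\to\infty$.
\end{proof}

The next statement follows by an averaging argument of Guruswami, Micciancio
and Regev~\cite{GMR}.  (The sharp form of their inequality, due to
Magazinov~\cite{Magazinov}, will not be needed.)

\begin{corollary}
\label{cor:covering}
If\/ $\Gamma\subset\R^n$ is unimodular, then $\mu(\Gamma)^2\le n/3$.
\end{corollary}

\begin{proof}
For any $h,y\in\R^n$, one has
$\dist(h,\Gamma)\le\dist(y,\Gamma)+\dist(h-y,\Gamma)$.  Average over
$y\in\R^n/\Gamma$.  By the Cauchy--Schwarz inequality
and~(\ref{eq:moment}), each term on the right has mean at most
$\sqrt{n/12}$.
\end{proof}

To pass to arbitrary integral lattices we use the lattice form of Zarhin's
trick~\cite{Zarhin}.

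\begin{lemma}
\label{lem:zarhin}
If $\Lambda\subset\R^d$ is integral of rank $d$, then the orthogonal sum
$\Lambda^8$ is contained in a unimodular lattice $\Gamma\subset\R^{8d}$.
Consequently, for all $\beta>0$,
\begin{equation}
\label{eq:gibbs}
  \int_{V(\Lambda)}e^{-\beta|y|^2}\,dy\ge e^{-\beta d/12}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda^*$ be the dual lattice and $m=\det\Lambda=[\Lambda^*:\Lambda]$,
so that $m\Lambda^*\subset\Lambda$.  By the Four Squares Theorem there is a
quaternion with integer coordinates and norm $m-1$.  Left multiplication by
it is an integer $4\times4$ matrix $Q$ with $Q^{\mathsf T}Q=(m-1)I$.  Let $Q$
act on $(\R^d)^4$, and put
\[
  \Gamma=\{(x,\,Qx+u):\ x\in(\Lambda^*)^4,\ u\in\Lambda^4\}.
\]
This lattice contains $\Lambda^8$, and has covolume
$(\covol\Lambda^*)^4(\covol\Lambda)^4=1$.  The inner product of two of its
elements is
\[
  m\langle x,x'\rangle+\langle Qx,u'\rangle+\langle u,Qx'\rangle
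  +\langle u,u'\rangle,
\]
in which each term is an integer.  So $\Gamma$ is unimodular.

Now $V(\Gamma)\subset V(\Lambda^8)=V(\Lambda)^8$, and $V(\Gamma)$ has unit
volume.  By Jensen's inequality and Proposition~\ref{prop:moment},
\[
  \Bigl(\int_{V(\Lambda)}e^{-\beta|y|^2}dy\Bigr)^{8}
  \ge\int_{V(\Gamma)}e^{-\beta|y|^2}dy\ge e^{-8\beta d/12}.\qedhere
\]
\end{proof}

For $\Lambda=\Z^d$ the two sides of~(\ref{eq:gibbs}) agree to first order
in~$\beta$, so the constant $1/12$ cannot be lowered.  The Gaussian weight
will now be replaced by a sharp cutoff.

\begin{proposition}
\label{prop:half}
If $\Lambda\subset\R^d$ is integral of rank $d$, and $k>1$, then
\[
  \vol\Bigl(V(\Lambda)\cap B\bigl(\sqrt{kd/12}\,\bigr)\Bigr)\ge1-\frac1k.
\]
\end{proposition}

\begin{proof}
For $u>0$ let $f(u)=\vol(V(\Lambda)\cap B(\sqrt u))$, a positive
nondecreasing function.  The set $\{(y,u):y\in V(\Lambda),\ |y|^2\le u\}$ is
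convex, so by the Brunn--Minkowski inequality $\log f$ is concave.  Let
$u_0=kd/12$, and let $\gamma\ge0$ be the slope of a supporting line to
$\log f$ at~$u_0$.  Then $f(u)\le f(u_0)e^{\gamma(u-u_0)}$ for all $u>0$.
If $\beta>\gamma$, it follows from~(\ref{eq:gibbs}) that
\[
  e^{-\beta u_0/k}\le\beta\int_0^\infty e^{-\beta u}f(u)\,du
  \le f(u_0)\,e^{-\gamma u_0}\,\frac{\beta}{\beta-\gamma}.
\]
If $\gamma>0$, the choice $\beta=k\gamma$ yields $f(u_0)\ge1-1/k$.  If
$\gamma=0$, letting $\beta\to0$ yields $f(u_0)\ge1$.
\end{proof}

This bound never reaches~$1$, which is the value that an exact packing
theorem requires.  The gap is closed by Kneser's theorem~\cite{Kneser}: if
$A_1,A_2$ are nonempty compact subsets of a compact connected abelian
group~$T$ with Haar measure $\vol$, then
\begin{equation}
\label{eq:kneser}
  \vol(A_1+A_2)\ge\min(\vol A_1+\vol A_2,\ \vol T).
\end{equation}

\begin{corollary}
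\label{cor:volume}
Let $\Lambda\subset\R^d$ be an integral lattice of any rank.  Then
\begin{subequations}
\begin{alignat}{2}
  \vol\bigl(V(\Lambda)\cap B(s)\bigr)&\ge1,&\qquad
     &\text{if}\quad s^2\ge2d/3,\label{eq:vola}\\
  \vol\bigl(V(\Lambda)\cap B(s)\bigr)&\ge\min(2,\covol\Lambda),&
     &\text{if}\quad s^2\ge9d/4,\label{eq:volb}\\
  \vol\bigl(V(\Lambda)\cap B(s)\bigr)&\ge\min(4,\covol\Lambda),&
     &\text{if}\quad s^2\ge9d.\label{eq:volc}
\end{alignat}
\end{subequations}
\end{corollary}

\begin{proof}
If the rank is less than $d$, adjoin to $\Lambda$ an orthogonal basis of its
orthogonal complement, made of vectors of length~$4$.  The result is an
integral lattice of rank~$d$ and covolume at least~$4$, with a smaller
Voronoi cell.  So we may assume that the rank is~$d$.

Let $A(r)$ be the image of $B(r)$ in the torus $T=\R^d/\Lambda$, which has
volume $\covol\Lambda\ge1$.  A point of $T$ lies in $A(r)$ exactly when its
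shortest representatives lie in $B(r)$.  Hence
$\vol A(r)=\vol(V(\Lambda)\cap B(r))$.  For a positive integer~$j$, the set
$A(jr)$ is the sum of $j$ copies of $A(r)$.  By~(\ref{eq:kneser}) and
Proposition~\ref{prop:half},
\[
  \vol A\bigl(j\sqrt{kd/12}\,\bigr)\ge\min\bigl(j(1-1/k),\ \covol\Lambda\bigr).
\]
The three statements are the cases $(j,k)=(2,2)$, $(3,3)$ and $(6,3)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(1)}
\label{sec:part1}

To apply the preceding estimate, a lattice must be attached to each point of
an $l$-even set.

\begin{lemma}
\label{lem:local}
If $X$ is $l$-even and $Y\subset X$ is a nonempty subset of diameter at most
$\sqrt l$, then the differences of points of\/ $Y$ generate an even lattice.
\end{lemma}

\begin{proof}
Translate so that $0\in Y$.  For $z,z'\in Y$, the numbers $|z|^2$ and
$2\langle z,z'\rangle=|z|^2+|z'|^2-|z-z'|^2$ are even integers.  So every
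integer combination of points of $Y$ has even norm.  In particular the
nonzero ones have norm at least~$2$, and the group is discrete.
\end{proof}

\begin{definition}
\label{def:cell}
Let $X$ be $l$-even, and fix $s>0$ with $16s^2\le l$.  For $x\in X$, let
$\Lambda_x$ be the group generated by the vectors $z-x$ with
$z\in X\cap B(x,2s)$.  By Lemma~\ref{lem:local} it is an even lattice.  Define
\begin{align*}
  C_x&=x+\bigl(V(\Lambda_x)\cap B(s)\bigr),\\
  V_x&=\{y\in\R^d:\ |y-x|\le|y-z|\text{ for all }z\in X\}.
\end{align*}
\end{definition}

The sets $V_x$ are the Voronoi cells of $X$.  They have disjoint interiors.

\begin{lemma}
\label{lem:cell}
For each $x\in X$, one has $C_x\subset V_x$.
\end{lemma}

\begin{proof}
Let $y\in C_x$ and $z\in X$.  If $|z-x|\le2s$, then $z-x\in\Lambda_x$, and
$|y-x|\le|y-z|$ because $y-x\in V(\Lambda_x)$.  If $|z-x|>2s$, then
$|y-z|>s\ge|y-x|$.
\end{proof}

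\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Take $s^2=2d/3$, so that $16s^2\le l$.  By~(\ref{eq:vola}), each $C_x$ has
volume at least~$1$.  The sets $C_x$ with $x\in[-t,t]^d$ lie in
$[-t-s,t+s]^d$, and by Lemma~\ref{lem:cell} their interiors are disjoint.
Hence there are at most $(2t+2s)^d$ of them, and $\rho(X)\le1$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main}(2),(3); Rigidity and lower bounds}
\label{sec:part23}

\subsection{The case of equality}

For later use, the argument will be given in any dimension $d\ge2$.  Let
$\delta_d$ be the least determinant of an even lattice of rank~$d$.  Thus
$\delta_d=1$ if $8\mid d$.

A vector $v$ of a lattice $\Lambda$ of rank $d$ is \emph{relevant} if the
bisector of $0$ and~$v$ contains a facet of $V(\Lambda)$.  Relevant vectors
have length at most $2\mu(\Lambda)$, and they come in opposite pairs.  They
generate~$\Lambda$, since any two cells of the Voronoi tiling are joined by a
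chain of cells in which consecutive ones share a facet.

\begin{proposition}
\label{prop:rigid}
Let $d\ge2$.  In the setting of Definition~\ref{def:cell}, suppose that $X$
is periodic, that $\rho(X)=\delta_d^{-1/2}$, and that
$\vol C_x\ge\delta_d^{1/2}$ for all $x\in X$.  Then the following hold.
\begin{enumerate}
\item Each $\Lambda_x$ has rank $d$, determinant $\delta_d$ and covering
  radius at most~$s$; and $V_x=x+V(\Lambda_x)$.
\item If also $36\,\mu(\Lambda_x)^2\le l$ for all $x\in X$, then $X$ is a
  translate of an even lattice of determinant~$\delta_d$.
\end{enumerate}
\end{proposition}

\begin{proof}
The average of $\vol V_x$ over a period is $1/\rho(X)=\delta_d^{1/2}$.  By
Lemma~\ref{lem:cell} and the hypothesis,
$\vol C_x=\vol V_x=\delta_d^{1/2}$ for every~$x$.  Nested convex bodies of
equal volume coincide, so $C_x=V_x$.  In particular $C_x$ is a polytope.

Suppose that $V(\Lambda_x)$ had a point outside $B(s)$.  The segment from $0$
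to that point would cross the sphere of radius~$s$ at an interior point of
$V(\Lambda_x)$.  The boundary of $C_x$ would then contain an open piece of a
sphere, which is impossible for a polytope when $d\ge2$.  So
$V(\Lambda_x)\subset B(s)$, and part~(1) follows.

For part (2), let $R_x$ be the set of relevant vectors of $\Lambda_x$.  Each
facet of $V_x$ lies in the bisector of $x$ and some point of~$X$, and that
point is the reflection of $x$ in the facet.  As $V_x=x+V(\Lambda_x)$, it
follows that $x+R_x\subset X$.  Let $z\in x+R_x$.  The set
\[
  Y=\{x,z\}\cup(x+R_x)\cup(z+R_z)
\]
lies in $X$.  Any two of its points are joined by at most three relevant
vectors, each of length at most $\sqrt l/3$.  By Lemma~\ref{lem:local}, the
differences of points of~$Y$ generate an even lattice.  It contains both
$\Lambda_x$ and $\Lambda_z$, and its determinant is at least~$\delta_d$.  So
it equals both, and $\Lambda_z=\Lambda_x$.

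By induction along sums of relevant vectors, every $z\in x+\Lambda_x$ belongs
to $X$ and has $V_z=z+V(\Lambda_x)$.  These cells already cover~$\R^d$, so
$X$ has no other points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
A translate of an even unimodular lattice is $l$-even and has density~$1$.
For the converse, take $s^2=2d/3$.  By~(\ref{eq:vola}) and
Proposition~\ref{prop:rigid}(1), each $\Lambda_x$ is unimodular.  By
Corollary~\ref{cor:covering}, $36\,\mu(\Lambda_x)^2\le12d\le l$.  Now apply
Proposition~\ref{prop:rigid}(2).
\end{proof}

\subsection{The size of the cutoff}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
By Corollary~\ref{cor:covering}, $a\le4d/3$.  So $11d$ is an even integer
exceeding both $a$ and $32d/3$, and $L(a,d)\le11d$ by part~(1).

Let $\omega_d$ be the volume of the unit ball.  Taking $r^2=d/2\pi$ in
$\omega_dr^de^{-\pi r^2}\le\int e^{-\pi|y|^2}dy=1$ shows that the ball of
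squared radius $d/(2\pi e)$ has volume at most~$1$.  By the
Minkowski--Hlawka theorem~\cite{Cassels}, for any centered ball of volume
less than~$2$ there is a lattice of covolume~$1$ with no nonzero point in
the ball.  Apply this to a slightly larger ball, and then shrink the lattice
slightly.  The result has density greater than~$1$ and minimal norm greater
than $d/(2\pi e)$.  Its nonzero norms lie in the set~(\ref{eq:allowed})
whenever $l\le d/(2\pi e)$.  Hence $L(a,d)>d/(2\pi e)$.

Finally, let $m=\lfloor d/3\rfloor$, and choose three disjoint sets
$I_1,I_2,I_3$ of $m$ coordinates each.  Let $h_0=0$.  For $i=1,2,3$, let
$h_i$ have entry $\frac12$ on the two sets $I_j$ with $j\ne i$, and entry $0$
elsewhere.  The lattice $D_d=\{x\in\Z^d:\sum x_i\in2\Z\}$ is even, of
covolume~$2$.  For $i\ne j$, the vector $h_i-h_j$ has $2m$ entries equal to
$\pm\frac12$.  So points in different cosets $h_i+D_d$ are at squared
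distance at least $m/2$.  The union of the four cosets has density~$2$.  Its
nonzero squared distances lie in~(\ref{eq:allowed}), with $a=2$, for every
even $l$ with $2\le l\le m/2$.  Hence $L(2,d)>m/2$.
\end{proof}

\begin{remark}
The uniqueness statement in Theorem~\ref{thm:main}(2) fails whenever
$2\le l<d/4$.  Take $h=(\frac12-\varepsilon,\frac12,\dots,\frac12)$ with
$\varepsilon>0$ small.  Then $D_d\cup(h+D_d)$ is periodic, $l$-even and of
density~$1$.  It is not a translate of a lattice, because $2h\notin D_d$.
\end{remark}

\section{Other dimensions and other lattices}
\label{sec:final}

\subsection{Even lattices of least determinant}

Theorem~\ref{thm:main} will now be extended to all $d\ge2$.  The lattices
$A_1,A_2,A_3,D_4,D_5,E_6,E_7$ have determinants $2,3,4,4,4,3,2$.  By adding
copies of $E_8$, one sees that $\delta_d\le4$ in every dimension.

\begin{theorem}
\label{thm:general}
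Let $d\ge2$.  If $l\ge36d$, the greatest density of an $l$-even subset of\/
$\R^d$ is $\delta_d^{-1/2}$.  If $l\ge81d$, the periodic $l$-even sets of
this density are exactly the translates of the even lattices of rank $d$ and
determinant~$\delta_d$.
\end{theorem}

\begin{proof}
These lattices are $l$-even and have the stated density.  Now let $X$ be
$l$-even, and take $s^2=9d/4$, so that $16s^2=36d$.  Since $\delta_d\le4$
and $\Lambda_x$ is even, (\ref{eq:volb}) gives $\vol C_x\ge\delta_d^{1/2}$
for all~$x$.  The density bound follows as in~\S\,\ref{sec:part1}.  The last
statement follows from Proposition~\ref{prop:rigid}, because
$36\,\mu(\Lambda_x)^2\le36s^2=81d$.
\end{proof}

\subsection{The square and cubic lattices}

Let $K\subset[1,\infty)$ be bounded, with $1\in K$.  In the terminology
of~\cite{GV}, a set is \emph{$K$-admissible} if its nonzero distances lie in
$K\cup(\sup K,\infty)$.  It is asked in \cite[\S\,2]{GV} whether $\Z^2$ is a
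densest $K$-admissible set for some finite~$K$.  It is noted there that the
answer for $\Z^d$ is negative when $d\ge4$.  The remaining dimensions are
settled by the following.

\begin{theorem}
\label{thm:cubic}
Let $d=2$ or $3$, and let $K$ consist of the numbers $\sqrt m$, where
$1\le m\le968$ and $m$ is a sum of $d$ squares of integers.  Then $\Z^d$ is a
densest $K$-admissible subset of\/ $\R^d$.
\end{theorem}

\begin{proof}
Note that $968=22^2+22^2$, and that $7$ is not a sum of three squares.
Multiply a $K$-admissible set by $\sqrt2$, and call the result~$X$.  Then $X$
is $44^2$-even, and no two of its points are at squared distance~$14$.  We
must show that $\rho(X)\le2^{-d/2}$.

Take $s=6$ in Definition~\ref{def:cell}, and put $W_x=V_x\cap B(x,6)$.  Since
$36\ge9d$, Lemma~\ref{lem:cell} and~(\ref{eq:volc}) give
\begin{equation}
\label{eq:W}
  \vol W_x\ge\min(4,\covol\Lambda_x).
\end{equation}
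Call $x$ \emph{crowded} if $\covol\Lambda_x<2^{d/2}$.  Every other point has
$\vol W_x\ge2^{d/2}$.

Let $x$ be crowded.  By reduction theory~\cite[Chap.~II]{Cassels},
$\Lambda_x$ has a basis whose norms have product at most
$\frac43\det\Lambda_x\le4$ if $d=2$, and at most $2\det\Lambda_x\le14$ if
$d=3$.  These norms must all equal~$2$.  So $\Lambda_x$ is a root lattice,
namely $A_2$, $A_3$ or $A_1\oplus A_2$, of determinant $3$, $4$ or~$6$.  It
has the following properties.
\begin{itemize}
\item Its covolume is at least $c$, where $c=\sqrt3$ if $d=2$ and $c=2$ if
  $d=3$.
\item Its squared covering radius is at most one quarter of the sum of the
  norms of a basis, hence at most $3/2$.
\item It lies in no larger even lattice.  Such a lattice would have
  determinant at most $6/4$, and would be even unimodular of rank $2$ or~$3$.
\item It contains vectors $v_1,v_2$ such that $v_1$, $v_2$ and $v_1-v_2$ have
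  norm~$14$.  Indeed it contains $A_2$, which represents $14$ and is
  invariant under rotation through~$\pi/3$.
\end{itemize}
Fix $v_1,v_2$ depending only on the subset $\Lambda_x\subset\R^d$, and put
$v_0=0$.  By Lemma~\ref{lem:local} and the third property,
$X\cap B(x,22)\subset x+\Lambda_x$.  Hence
\begin{equation}
\label{eq:near}
  z\in x+\Lambda_x\quad\text{and}\quad\Lambda_z\subset\Lambda_x,
  \qquad\text{for all }z\in X\cap B(x,10).
\end{equation}

To each crowded $x$ attach the three tiles $x+v_i+V(\Lambda_x)$, $i=0,1,2$.
They lie in $B(x,5)$, because $\sqrt{14}+\sqrt{3/2}<5$.  All these tiles have
disjoint interiors.  To see this, suppose that a tile of $x$ overlaps a tile
of~$x'$.  Then $|x-x'|\le10$.  By~(\ref{eq:near}), applied to both points,
$\Lambda_x=\Lambda_{x'}$ and the two tiles belong to the same lattice tiling.
So $x+v_i=x'+v_j$, and $x-x'$ has norm $0$ or~$14$.  The latter is excluded,
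so $x=x'$ and $i=j$.

Let $E$ be the set of crowded points, and $F$ the set of the other points of
$X$ within distance $10$ of~$E$.  If $z\in F$, then by~(\ref{eq:near}),
$\Lambda_z$ is a proper sublattice of $\Lambda_x$ for some $x\in E$.  So
$\vol W_z\ge\min(4,2c)=2c$ by~(\ref{eq:W}).  Moreover, if $y$ lies in a tile
of~$x$, a point $z\in X$ nearest to $y$ satisfies $|z-y|\le5$ and
$|z-x|\le10$.  Thus the sets $W_z$, $z\in E\cup F$, cover all the tiles.

Let $e_t$ and $f_t$ count the points of $E$ and $F$ in $[-t,t]^d$, and let
$S_t$ be the sum of $\vol W_z$ over these points.  Since $X$ is uniformly
discrete, the preceding two paragraphs give
\[
  S_t\ge3c\,e_t-O(t^{d-1}),\qquad\qquad S_t\ge c\,e_t+2c\,f_t.
\]
Averaging these with weights $\frac14$ and $\frac34$ yields
$S_t\ge\frac32c\,(e_t+f_t)-O(t^{d-1})$.  In both dimensions
$\frac32c>2^{d/2}$.  Adding the volumes of the remaining sets $W_x$ with
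$x\in[-t,t]^d$, one obtains
\[
  (2t+12)^d\ge2^{d/2}\,\#\bigl(X\cap[-t,t]^d\bigr)-O(t^{d-1}),
\]
and the theorem follows.
\end{proof}

\subsection{Discussion}

Theorem~\ref{thm:main} determines the order of $L(a,d)$, but not the best
constant.  For $a=2$ it leaves $L(2,d)/d$ between $\frac16-o(1)$ and
$\frac{32}3+o(1)$.  In the three previously known cases, the values found by
linear programming are far smaller than ours.  Nor does our argument produce
an auxiliary function: whether the linear programming bound of
\cite[Thm.~3]{GV} becomes sharp for large~$l$ is not decided here.

The losses in the constant are easy to locate.  The scale $d/12$ of
Proposition~\ref{prop:moment} is multiplied by $2$ in
Proposition~\ref{prop:half}, by $4$ in the use of Kneser's theorem, and by
$16$ in Definition~\ref{def:cell}.  The last factor arises because
integrality is imposed on every pair of neighbors of a point, including
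nearly antipodal pairs.  An argument using only typical pairs might reduce
it considerably.

\section*{Appendix: Packings of the line with no periodic optimum}
\renewcommand\thesection{A}
\setcounter{theorem}{0}
\setcounter{equation}{0}

When $d=1$ and $K$ is finite, a densest $K$-admissible set can be taken to be
periodic~\cite{GV}.  The same was conjectured for every compact $K$
\cite[Conj.~4]{GV}, though Gon\c{c}alves and Vedana allowed that it might be
false.  A counterexample is obtained by encoding the $2$-adic odometer in the
gaps between consecutive points.

\begin{theorem}
There is a compact set $K\subset[1,4]$, containing $1$, such that no periodic
$K$-admissible subset of\/ $\R$ has maximal density.
\end{theorem}

\begin{proof}
Let $\Z_2$ denote the $2$-adic integers, and list the cosets of the subgroups
$2^k\Z_2$, $k\ge1$, as $U_1,U_2,\dotsc$.  Define continuous functions on
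$\Z_2$ by
\[
  h=\sum_{i\ge1}100^{-i}\,\mathbf 1_{U_i},\qquad\qquad
  g(\omega)=c+h(\omega+1)-h(\omega),
\]
with $c$ chosen so that $\min g=1$.  Then $0\le h\le\frac1{99}$,
$1\le c\le\frac{100}{99}$, and $1\le g<1.03$.

For $j\le3$, the sum $g(\omega_1)+\dots+g(\omega_j)$ determines the multiset
$\{\omega_1,\dots,\omega_j\}$.  Indeed, suppose that two multisets of
size~$j$ give the same sum.  Let $\nu$ be the difference of their counting
measures, and $\nu^+$ its translate by~$1$.  Then
$\sum_i100^{-i}(\nu^+-\nu)(U_i)=0$.  The coefficients are integers of
absolute value at most~$6$, so they all vanish, and $\nu^+=\nu$.  Since $\nu$
has finite support, $\nu=0$.

Now put
\[
  K_j=\{g(\omega)+\dots+g(\omega+j-1):\omega\in\Z_2\}\subset[j,\,1.03j],
  \qquad K=K_1\cup K_2\cup K_3\cup\{4\}.
\]
This set is compact and contains~$1$.  The set $\{nc+h(n):n\in\Z\}$ has
consecutive gaps $g(n)$.  It is therefore $K$-admissible, and its density
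is~$1/c$.

Let $X$ be periodic and $K$-admissible.  Each gap of $X$ is either
\emph{long}, meaning at least~$2$, or \emph{short}, meaning equal to
$g(\omega)$ for a unique label~$\omega$.  The sum of two consecutive short
gaps must lie in $K_2$, so their labels differ by~$\pm1$.  The sum of three
must lie in $K_3$, so their labels are distinct.  Hence along a run of short
gaps, the labels either increase by~$1$ throughout or decrease by~$1$
throughout.  By telescoping, a run of $m$ short gaps has total length at
least $mc-\frac1{99}$.

The labels in a run never repeat, so the periodic set $X$ has a long gap.  A
period of~$X$ thus splits into blocks, each consisting of one long gap
followed by $m\ge0$ short ones.  Such a block has $m+1$ gaps, and length at
least $2+mc-\frac1{99}>(m+1)c$.  Therefore $\rho(X)<1/c$.
\end{proof}

\end{document}
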